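\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,bbm,fullpage}
\usepackage{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbbm{1}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\Rem}{\mathcal{R}_n}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The tight constant in the Koml\'os--Major--Tusn\'ady approximation of the empirical process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Koml\'os--Major--Tusn\'ady theorem couples the empirical process of $n$ observations with a Brownian bridge so that the two differ by at most a constant multiple of $n^{-1/2}\log n$. We prove that the optimal constant is $1/4$. The lower bound uses only the fact that a distribution function cannot decrease, so to first order this is the only obstacle to Gaussian approximation. We also find the optimal oscillation of the error at every polynomially small failure probability. The proof corrects a quantile coupling by a flow which preserves the law of the Brownian bridge.
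\end{abstract}

Let $\hat F_n$ be the empirical distribution function of $n$ independent observations with distribution function $F$. Two classical results control $\hat F_n-F$ at a finite sample size. The first is the inequality of \citet{dkw}, whose best constant was found by \citet{massart}. \citet{reeve} recently gave a short martingale proof which covers every failure probability and adapts to sub-intervals. The second is the theorem of \citet{kmt}, which controls the whole path, and hence all bands and sub-intervals at once. It states that the sample can be coupled with a Brownian bridge $B$ so that the remainder
\[
\Rem(t):=n\{\hat F_n(t)-F(t)\}-\sqrt n\,B(F(t))
\]
satisfies, for universal constants $A,A',\lambda>0$ and all $\xi\ge0$,
\begin{equation}\label{eq:kmt}
\Prob\bigl\{\|\Rem\|_\infty>A\log n+\xi\bigr\}\le A'e^{-\lambda \xi}.
\end{equation}
The same authors showed that the order $\log n$ is unavoidable. \citet{bm} obtained $A=12$, $A'=2$ and $\lambda=1/6$, and \citet{dudley} presents their proof alongside that of \citet{massart}. Further developments include the local version of \citet{mvz}, the sharper quantile inequalities of \citet{cp}, and the approach of \citet{chatterjee} to the random walk by Stein's method. To our knowledge, however, the smallest achievable multiple of $\log n$ has remained unknown.

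Our main result identifies it.

\begin{theorem}\label{thm:main}
For every $F$ there is a sequence of couplings such that
\[
\Prob\bigl\{\|\Rem\|_\infty\le c\log n\bigr\}\to1\qquad\text{for all }c>1/4 .
\]
If $F$ is continuous and $c<1/4$, then this probability tends to zero for every sequence of couplings.
\end{theorem}

The same construction treats small failure probabilities. Write $\osc v:=\sup v-\inf v$, and note that $\|\Rem\|_\infty\le\osc\Rem$.

\begin{theorem}\label{thm:tail}
Let $\gamma>0$. If $c>(1+\gamma)/2$, then for all large $n$ and every $F$ there is a coupling with
\[
\Prob\bigl\{\osc\Rem>c\log n\bigr\}\le n^{-\gamma}.
\]
If $F$ is continuous and $c<(1+\gamma)/2$, then for all large $n$ there is no such coupling.
\end{theorem}

Thus, for $\xi=(\gamma/2)\log n$ and large $n$, the bound \eqref{eq:kmt} can be achieved with $\lambda=2$, $A'=1$ and any $A>1/2$. Our first corollary shows that this exponent is the largest possible.

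\begin{corollary}\label{cor:constants}
Let $F$ be continuous. If \eqref{eq:kmt} holds for all $n$ and $\xi$, then $A\ge1/4$ and $\lambda\le2$.
\end{corollary}

Our second corollary gives the exact rate in Donsker's theorem for the L\'evy--Prokhorov distance associated with the oscillation norm. In its coupling form, this distance is the infimum $\pi_n$ of all $\varepsilon>0$ such that some coupling has $\Prob\{n^{-1/2}\osc\Rem>\varepsilon\}\le\varepsilon$.

\begin{corollary}\label{cor:prokhorov}
If $F$ is continuous, then $\pi_n=\{3/4+o(1)\}\,n^{-1/2}\log n$.
\end{corollary}

These results are asymptotic, and we give no useful value for the sample size at which they take effect. The coupling in Theorem~\ref{thm:tail} depends on $\gamma$. We do not claim that a single coupling satisfies \eqref{eq:kmt} for all $\xi$ with both $A=1/4$ and $\lambda=2$.

The lower bounds are an instance of the argument of \citet{bartfai} and \citet{er}, so the work lies in the upper bounds. We start from a version of the dyadic construction of \citet{kmt}. Its error is close to an explicit functional of the Gaussian path, which collects a skewness term from each of about $\log n$ scales. We then move the Gaussian path along a divergence-free vector field, which leaves its law unchanged. At each scale the field is chosen so that large contributions to the error point away from the nearer edge of the permitted band. The use of divergence-free corrections to reduce a supremum norm is familiar from \citet{bb}, although our construction is different.

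Section~\ref{sec:main} proves both theorems from four lemmas. Section~\ref{sec:field} constructs the vector field. The technical lemmas are proved in Section~\ref{sec:technical}, and the corollaries in Section~\ref{sec:cor}.

\section{Proof of Theorems \ref{thm:main} and \ref{thm:tail}}\label{sec:main}

By the quantile transform we may assume that $F$ is uniform on $[0,1]$. We stretch time by a factor $n$ and put $N(t):=n\hat F_n(t/n)$ and $\beta(t):=\sqrt nB(t/n)$. The remainder becomes $N(t)-t-\beta(t)$ for $t\in[0,n]$. Throughout, $L:=\log n$.

\begin{proof}[Proof of the lower bounds]
Let $r:=c'L$ for a constant $c'>0$. Since $N$ is non-decreasing, an increment of $\beta$ below $-2r+o(1)$ on an interval of length $r$ forces $\osc\Rem\ge r-o(1)$. Write $\beta(t)=\beta_0(t)-t\beta_0(n)/n$ for a Brownian motion $\beta_0$. We have $|\beta_0(n)|\le n^{3/4}$ outside an event whose probability is smaller than any power of $n$. There are $\lfloor n/r\rfloor$ independent increments of $\beta_0$ over intervals of length $r$, and each is below $-2r$ with probability $n^{-2c'+o(1)}$. Hence $\osc\Rem\ge c'L-o(1)$ with probability tending to one if $c'<1/2$, and with probability at least $n^{1-2c'-o(1)}$ if $c'>1/2$. As $\|\Rem\|_\infty\ge\frac12\osc\Rem$, both lower bounds follow.
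\end{proof}

For the upper bounds, fix $\gamma>0$. Let $\eta>0$ be small, with $1/\eta$ a power of two, and set
\[
K:=p:=\eta^{-4},\qquad k:=2^p,\qquad m:=1+1/\eta .
\]
Let $\kappa$ be an integer which is large in terms of $\gamma$ and $\eta$. Constants $C,C_0,C_1,\dots$ depend only on $\gamma$, while $C'$ may also depend on $\eta$ and $\kappa$. We always take $n$ large. An event is \emph{likely} if its complement has probability $O(n^{-\gamma-\eta/2})$.

Regard $[0,n]$ as a circle. Divide it into $2^J$ \emph{base cells} of length $M\in[KL,2KL)$, and divide each base cell into $\kappa$ equal \emph{fine cells}. Let $\HH$ be the space of continuous functions on the circle which are affine on fine cells, modulo constants, with inner product $\ip xy:=\int\dot x\dot y$. The linear interpolation of $\beta$ is a standard Gaussian element $x$ of $\HH$. We use the representative with $x(0)=0$.

Let $\BB_h$ be the space of continuous functions on $[0,1]$ which vanish at both ends and are affine on each of $h$ equal parts, with inner product $\int_0^1\dot g\dot g'$. Suppose that an arc $I=[t,t+R]$ is cut into $h$ equal unions of fine cells, and write $\Delta_Ix:=x(t+R)-x(t)$. Define $z_I:=R^{-1/2}\Delta_Ix$, and define $g_I\in\BB_h$ by
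\[
g_I(u):=R^{-1/2}\{x(t+uR)-x(t)-u\Delta_Ix\},\qquad u\in\{0,1/h,\dots,1\}.
\]
Then $g_I$ is standard Gaussian in $\BB_h$, and it is independent of $z_I$ and of the increments of $x$ outside $I$. We view a function on $[0,1]$ as a function on $I$ by the affine change of variable, and extend it by zero. For a base cell $c$ cut into its fine cells we write $f_c$ in place of $g_c$, and we put $\|x\|_*:=\max_c\|f_c\|$.

For a base cell $c$ and a length $R\in\{M,2M,4M,\dots,n\}$, let $\EE_R(c)$ be $R^{-1}$ times the squared oscillation of $x$ over the points within distance $R$ of $c$. Put $Z:=\max_c\sum_R\EE_R(c)$.

\begin{lemma}\label{lem:energy}
For all $\xi\ge0$ we have $\Prob(Z>CL+\xi)\le n^{-\gamma-1}e^{-\xi/C}$.
\end{lemma}

Next we describe the error of the initial coupling. Let $\ell(q):=q\log q-q+1$. For $s\ge-\sqrt2$, let $\varphi(s)$ be the solution of $\ell(1+\varphi)=s^2/2$ which has the sign of $s$. For $s<-\sqrt2$, let $\varphi(s):=-1$. Up to this truncation, $\varphi$ is a Poisson analogue of the Kullback--Leibler modulus of \citet{reeve}. The function $\upsilon(s):=\varphi(s)-s$ is the gap between Poisson and Gaussian deviations of equal cost. Define
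\begin{align*}
D&:=\frac12\sum_Iz_Ig_I,\\
\Lambda(u)&:=M\int_0^1\bigl(\one_{\{v\le u\}}-u\bigr)\,\upsilon\bigl(\dot f_c(v)/\sqrt M\bigr)\,dv+\frac12z_cf_c(u)\quad\text{on each base cell }c .
\end{align*}
The sum runs over the dyadic subintervals $I$ of $[0,n]$ with $|I|\ge2M$, each cut into two halves. Both $D$ and $\Lambda$ are functions of $x$ with values in $\HH$, and $\|D\|_\infty\le CZ$.

\begin{lemma}\label{lem:local}
We have $0\le\upsilon(s)\le s^2/4$ and $|\upsilon'(s)|\le C|s|$. On a base cell $c$, the function $\Lambda$ is bounded by $C\|f_c\|(\|f_c\|+|z_c|)$, and the gradient of $\Lambda(u)$ in $(f_c,z_c)$ has norm at most $C(\|f_c\|+|z_c|)$. If $\|f_c\|^2+z_c^2\le C_1L$, then
\[
\osc_c\Lambda\le\tfrac14\|f_c\|^2+\tfrac1{12}z_c^2+C\eta L .
\]
\end{lemma}

\begin{lemma}\label{lem:initial}
There is a coupling of $N$ and $x$ under which it is likely that
\[
\sup_t|N(t)-t-x(t)-D(t)-\Lambda(t)|\le C\eta L .
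\]
\end{lemma}

We call a square-integrable Borel map $W:\HH\to\HH$ \emph{divergence-free} if $\E\ip{W(x)}{\nabla\Psi(x)}=0$ for every smooth $\Psi$ of compact support. We use the same term for other Gaussian spaces. The next lemma is the main step.

\begin{lemma}\label{lem:field}
There is a continuous function $G=G(x)$ on the circle, affine on fine cells, such that $W:=D+\Lambda-G$ is divergence-free and:
\begin{enumerate}
\item[(i)] it is likely that $\|G\|_\infty\le\{(1+\gamma)/4+C\eta\}L$ and $\|W\|_*\le C\eta\sqrt L$;
\item[(ii)] for every $x$ we have $\|G\|_\infty+\sqrt L\,\|W\|_*\le C'(L+Z)$;
\item[(iii)] the value of $G$ at the point $0$ has second moment at most $C'L$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of the upper bounds]
We use the superposition principle \citep[Theorem~8.2.1]{ags}. For a divergence-free $W$, it provides a random absolutely continuous curve $(x_s)_{s\in[0,1]}$ such that $\dot x_s=W(x_s)$ for almost all $s$ and every $x_s$ is standard Gaussian. Couple $N$ with $x_0$ as in Lemma~\ref{lem:initial}. Construct $\beta$ from $x_1$ by inserting independent Brownian bridges in the fine cells. It is likely that $\|\beta-x_1\|_\infty\le C\sqrt{ML/\kappa}\le\eta L$.

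Let $\Omega$ be the set of $x$ for which $Z\le CL$, $\|x\|_*^2\le CL$ and the bounds in (i) hold. The event $\{x\in\Omega\}$ is likely. On $\Omega$ we have $\osc W\le CL$, and everywhere we have $\osc W\le C'(L+Z)$. By Lemma~\ref{lem:energy},
\[
\E\int_0^1\{L+Z(x_s)\}\one_{\{x_s\notin\Omega\}}\,ds=O(Ln^{-\gamma-\eta/2}).
\]
By Markov's inequality, it is likely that this integral is below any given fixed multiple of $L$. Put $\bar G:=\int_0^1G(x_s)\,ds$. It is therefore likely that $x_0\in\Omega$ and that, for all $s$,
\[
\osc(x_s-x_0)\le CL,\qquad\|x_s-x_0\|_*\le C\eta\sqrt L,\qquad\|\bar G\|_\infty\le\Bigl(\frac{1+\gamma}4+C\eta\Bigr)L .
\]

On this event, $D$ and $\Lambda$ hardly change along the curve. For a dyadic interval of length $R$, the quantities $z_I$ and $g_I(1/2)$ start at size at most $C\sqrt L$ and move by at most $CL/\sqrt R$. Summing over $R\ge M$ gives $\|D(x_s)-D(x_0)\|_\infty\le CL/\sqrt K$. Lemma~\ref{lem:local} gives $\|\Lambda(x_s)-\Lambda(x_0)\|_\infty\le C\eta L$. Since $x_1=x_0+\int_0^1W(x_s)\,ds$ in $\HH$, it is likely that
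\[
\sup_t\bigl|N(t)-t-\beta(t)-\{\bar G(t)-\bar G(0)\}\bigr|\le C\eta L .
\]
Taking oscillations, with $\eta$ small, proves Theorem~\ref{thm:tail}. By (iii) we have $\E\bar G(0)^2\le C'L$, so $\|\Rem\|_\infty\le\{(1+\gamma)/4+C\eta\}L$ with probability tending to one. Letting first $\eta$ and then $\gamma$ tend to zero, a diagonal argument proves Theorem~\ref{thm:main}.
\end{proof}

\section{Proof of Lemma \ref{lem:field}}\label{sec:field}

We begin with a supply of divergence-free fields. For $g$ standard Gaussian in a Euclidean space, put
\[
\chi:=\one_{\{\|g\|^2>\eta L\}},\qquad\psi:=\min\bigl\{1,e^{(\|g\|^2-\eta L)/2}\bigr\}\le\frac{2+\|g\|^2}{\eta L}.
\]

\begin{lemma}\label{lem:null}
If $q$ is a homogeneous quadratic vector field with $\ip{q(g)}g\equiv0$, then $q-\E q$ and $\chi q-\psi\,\E q$ are divergence-free.
\end{lemma}

\begin{proof}
By Gaussian integration by parts, $V$ is divergence-free when $\delta(V):=\ip Vg-\operatorname{div}V$ vanishes as a distribution. Taking the Laplacian of $\ip qg=0$ gives $\operatorname{div}q=-\ip{\E q}g$, so $\delta(q)=\delta(\E q)$. Since $q$ is tangent to spheres, $\delta(\chi q)=\chi\ip{\E q}g$. As a function of $\|g\|^2$, $\psi$ is continuous and satisfies $\psi-2\psi'=\chi$. Hence $\delta(\psi\,\E q)=\chi\ip{\E q}g$ as well.
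\end{proof}

Extend $g\in\BB_h$ periodically, and define non-negative quadratic forms
\begin{align*}
S^+_u&:=\frac16\int_0^1(1-v)\,\dot g(u-v)^2\,dv,\qquad S^-_u:=\frac16\|g\|^2-S_u^+,\\
Q^+_u&:=\frac12\int_0^1\!\!\int_0^1v\,\frac{\{g(u+(1-v)r)-g(u-vr)\}^2}{r^2}\,dv\,dr .
\end{align*}
Define $Q^-_u$ in the same way, with the weight $v$ replaced by $1-v$. We use these formulas for $u\in h^{-1}\Z$ and interpolate linearly. By cyclic symmetry their means do not depend on $u$. Put $\tau:=(1+\log k)/4$.

\begin{lemma}\label{lem:solutions}
We have $\ip{S^\pm}g=\ip{Q^\pm}g=\pm\frac16\int_0^1\dot g^3$. Moreover $S^\pm_u\le\frac16\|g\|^2$ and $Q_u^\pm\le8\|g\|^2$. If $h=k$, then $\E Q^\pm_u\le\tau$.
\end{lemma}

\begin{proof}
The claims about $S^\pm$ follow from $\partial_uS^+_u=(\dot g(u)^2-\|g\|^2)/6$ and $\int_0^1\dot g=0$. For $Q^+$, let $\sigma(a,r):=\{g(a+r)-g(a)\}/r$. The integral $\int_0^1\sigma^3\,da$ equals $\int_0^1\dot g^3$ at $r=0$ and vanishes at $r=1$. Differentiating it in $r$ gives
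\[
\frac16\int_0^1\dot g^3=\frac12\int_0^1\!\!\int_0^1\sigma^2\{\sigma-\dot g(a+r)\}\,da\,\frac{dr}r .
\]
Let $\omega_{a,r}(u):=(u-a)/r$ on the arc $[a,a+r)$, and let it vanish elsewhere. Then $\int\dot g\,d\omega_{a,r}=\sigma-\dot g(a+r)$ for almost all $a$, and this integral depends only on the values of $\omega_{a,r}$ on $h^{-1}\Z$. Since $Q^+_u=\frac12\iint\sigma^2\omega_{a,r}(u)\,da\,dr/r$, the identity for $Q^+$ follows. Time reversal gives the one for $Q^-$.

The bound $Q_u^\pm\le8\|g\|^2$ follows from Hardy's inequality $\int_0^\infty r^{-2}(\int_0^rv)^2dr\le4\int_0^\infty v^2$. Finally, $\E\sigma^2\le\min(1/r,k)$, so $\E Q_u^\pm\le\frac14\int_0^1\min(1/r,k)\,dr=\tau$.
\end{proof}

The forms $Q^\pm$ have small mean, which makes them suitable for typical paths. The forms $S^\pm$ have small operator norm, which makes them suitable for large deviations. We now construct a field for each of $mp$ trees of arcs, and $G$ will be the average of these fields.

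\medskip\noindent\textbf{Step 1: the trees.}
Fix an offset $i\in\{0,\dots,m-1\}$ and a phase $j\in\{0,\dots,p-1\}$, and put $o_i:=M\lfloor i2^J/m\rfloor$. The \emph{root} is the whole circle, starting at $o_i$. The other nodes are the arcs of length $R=2^jk^rM<n$, $r\ge1$, with endpoints in $o_i+R\Z$. The root is cut into its at most $k$ children. An \emph{inner node} ($r\ge2$) is cut into its $k$ children. A \emph{leaf} ($r=1$) is cut into its $2^jk$ base cells. When a node $I$ is understood we write $z,g$ for $z_I,g_I$.

Let $G^0$ be the sum over all nodes of $\frac12zg+S^+-S^+_0$. For $v\in\BB_h$ placed on $I$ we have $\ip vx=|I|^{-1/2}\ip vg$. Put $\Gamma(I):=(\Delta_Ix)^3/(6|I|^2)$. Summing over the parts $I'$ of $I$,
\[
\sum_{I'}\Gamma(I')-\Gamma(I)=|I|^{-1/2}\Bigl(\frac16\int_0^1\dot g^3+\frac12z\|g\|^2\Bigr).
\]
By Lemma~\ref{lem:solutions} and telescoping, $\ip{G^0}x=\sum_c\Gamma(c)$. The same computation gives $\ip Dx=\sum_c\Gamma(c)$, because $\int\dot g^3=0$ when $h=2$. Both fields are quadratic with mean zero, so $G^0-D$ is divergence-free by Lemma~\ref{lem:null}.

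We now replace the term of $G^0$ at each node by a function $G_I$. At the root we take $G_I:=(S^+-S^-)/2$, which changes the term only by a constant. At other nodes we take
\begin{equation}\label{eq:node}
G_I:=\tfrac12zg+\alpha_IV^++(1-\alpha_I)V^-+\one_{\{I\text{ is a leaf}\}}\Lambda\one_I .
\end{equation}
Here $V^\pm-(S^+-S^+_0)$ will be divergence-free and will move only the path inside $I$. The weight $\alpha_I\in[0,1]$ will depend only on $g_{I'}$ for proper ancestors $I'$ of $I$. Conditioning on these variables shows that $\sum_IG_I-D-\Lambda$ is divergence-free.

\medskip\noindent\textbf{Step 2: one-sided fields at inner nodes.}
Let $\theta(u):=\min\{1,u/\eta,(1-u)/\eta\}$, and call the part of $I$ where $\theta=1$ its \emph{plateau}. For $q\in\{Q^\pm,S^\pm\}$, write $q_0=\ip{Tg}g$ with $T$ positive semi-definite on $\BB_h$, and put
\[
\tilde q(u):=q_u-\{1-\theta(u)\}q_0-\ip\theta g\,(Tg)(u).
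\]
Then $\tilde q\in\BB_h$ and $\ip{\tilde q}g=\ip qg$. At an inner node set
\[
V^\pm:=\pm\bigl\{(1-\chi)\tilde Q^\pm+\chi\tilde S^\pm-(1-\psi)\E\tilde Q^\pm-\psi\,\E\tilde S^\pm\bigr\}.
\]
By Lemmas~\ref{lem:null} and~\ref{lem:solutions}, $V^\pm-(S^+-S^+_0)$ is divergence-free. The main part of $\pm V^\pm$ is
\[
P^\pm:=(1-\chi)(Q^\pm-\E Q^\pm)+\chi S^\pm .
\]
With $e_I:=\|g\|^2$, Lemma~\ref{lem:solutions} gives
\begin{equation}\label{eq:range}
-\tau\le P^\pm\le\tfrac14e_I+C\eta L .
\end{equation}
Let $q=Q^\pm$ if $\chi=0$ and $q=S^\pm$ if $\chi=1$. Then
\[
|V^\pm\mp P^\pm|\le(1-\theta)(q_0+\tau)+|\ip\theta g|\,\|Tg\|+\|T\theta\|+C'\psi .
\]
We have $\|Tg\|^2\le8q_0$, $\|T\theta\|\le C\eta^{-1/2}$ and $\ip\theta g=\{g(\eta)+g(1-\eta)\}/\eta$. For any base cell $c\subseteq I$ and $R=|I|$, we also have $z^2+\|g\|_\infty^2\le C\EE_R(c)$ and $\|g\|^2\le C'\EE_R(c)$. Put $\MM_I:=\tau+Q_0^++Q_0^-+\chi\|g\|^2$. On the cell $c$ we obtain
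\begin{equation}\label{eq:error}
\bigl|G_I-\alpha_IP^++(1-\alpha_I)P^-\bigr|\le C\bigl(\eta+\one_{\{c\not\subseteq\text{plateau}\}}\bigr)\MM_I+C\eta^{-3}\{1+\EE_R(c)\}.
\end{equation}

\medskip\noindent\textbf{Step 3: one-sided fields at leaves.}
Let $f$ be the projection of $x$ onto the subspace of $\HH$ of functions which vanish outside $I$ and at the endpoints of base cells. Put $e_I:=\|g\|^2+\|f\|^2$ and $z_*:=\max_{c\subseteq I}|z_c|$. Define
\[
\lambda^\pm:=\max_{\text{plateau}}(\mp\Lambda),\qquad Y^\pm:=\frac{\lambda^\pm f}{1+\|f\|^2},\qquad U^\pm:=\delta(Y^\pm)\,\theta-\ip\theta x\,Y^\pm,
\]
where $\delta$ acts in the variable $f$. Adding a multiple of $\theta$ to $x$ does not change $Y^\pm$. So, by Gaussian integration by parts, both terms of $U^\pm$ pair with $\nabla\Psi$ to give $\E\ip{Y^\pm}{\nabla\partial_\theta\Psi}$. Hence $U^\pm$ is divergence-free. Lemma~\ref{lem:local} gives
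\begin{equation}\label{eq:shift}
|\delta(Y^\pm)-\lambda^\pm|\le C'(1+z_*),\qquad\|\ip\theta xY^\pm\|\le\frac{C\|g\|(\|f\|+z_*)}{\sqrt{\eta kM}} .
\end{equation}
Set $V^\pm:=\pm(\tilde S^\pm-\E\tilde S^\pm+U^\pm)$. Let $P^\pm:=S^\pm+\lambda^\pm\pm\Lambda$ on the plateau, and $P^\pm:=0$ elsewhere.

Suppose that $Z\le CL$ and $e_I\le CL$. Clearly $P^\pm\ge0$. Since $\Lambda$ vanishes at the ends of base cells, $\lambda^\pm\pm\Lambda$ is at most the sum of the oscillations of $\Lambda$ over at most two distinct cells. For these cells $z_c=z/\sqrt h+\sqrt h\,\Delta_cg$, so their values $z_c^2$ sum to at most $\|g\|^2+C\eta L$. Lemma~\ref{lem:local} now yields
\[
P^\pm\le\tfrac16\|g\|^2+\tfrac14\|f\|^2+\tfrac1{12}\|g\|^2+C\eta L,
\]
which is \eqref{eq:range}. The term $\ip\theta xY^\pm$ has supremum norm at most $\sqrt M$ times its norm in $\HH$, and so at most $C\eta L$ by \eqref{eq:shift}. Thus \eqref{eq:error} also holds at leaves, with $\MM_I:=L$.

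\medskip\noindent\textbf{Step 4: the weights.}
Write $I^*$ for the parent of $I$, and put $e_I:=\|g\|^2$ at the root. The sum $e_I+e_{I^*}$ is chi-squared with at most $C'$ degrees of freedom. By a union bound it is likely that, for every non-root node of every tree,
\begin{equation}\label{eq:budget}
e_I+e_{I^*}\le2\log(n/|I|)+2(\gamma+\eta)L .
\end{equation}
Assume this, and that $Z\le CL$. For a large constant $C_0$ define
\[
w_I:=\Bigl(\frac\gamma4+C_0\eta\Bigr)L+\tau\,\frac{\log(n/|I|)}{\log k}.
\]
We define an affine function $y_I$ on each non-root node, from the top down. For a child of the root, $y_I$ is the restriction of the root's function $(S^+-S^-)/2$. Given $y_I$, set
\[
a:=(w_I-\max y_I)_+,\qquad b:=(w_I+\min y_I)_+,\qquad\alpha_I:=\frac a{a+b},
\]
with $0/0:=1/2$. Put $y_I':=y_I+\alpha_IP^+-(1-\alpha_I)P^-$. The children of $I$ inherit the restrictions of $y_I'$.

We claim that $|y_I|\le w_I$ and $\osc y_I\le\frac14e_{I^*}+C\eta L$, with $C$ independent of $C_0$. For children of the root this follows from \eqref{eq:budget}, as $|S^+-S^-|\le\frac16\|g\|^2$. Suppose that it holds at $I$. If $C_0$ is large enough, then \eqref{eq:budget} and \eqref{eq:range} give
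\[
a+b=2w_I-\osc y_I\ge\max P^\pm .
\]
Hence $\alpha_IP^+\le a$ and $(1-\alpha_I)P^-\le b$. Together with $P^\pm\ge-\tau$, this gives $|y_I'|\le w_I+\tau$, which is the required bound for the children. The oscillation of $y_I'$ on a child is at most $2w_I/k+\tau+\frac14e_I+C\eta L$, and $2w_I/k+\tau\le\eta L$. This proves the claim. In particular, at every leaf,
\begin{equation}\label{eq:walls}
|y'_I|\le w_I+\tau\le\Bigl(\frac{1+\gamma}4+C\eta\Bigr)L .
\end{equation}

\medskip\noindent\textbf{Step 5: averaging the errors.}
Let $G$ be the average of $\sum_IG_I$ over the $mp$ trees. In a single tree, $\sum_IG_I$ differs from the function in \eqref{eq:walls} by the sum of the errors \eqref{eq:error} over the nodes containing the cell $c$. Let $\MM_R(c)$ be the largest value of $\MM_I$ among the $m$ nodes of length $R$ which contain $c$, one for each offset.

\begin{lemma}\label{lem:majorant}
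It is likely that $\sum_R\MM_R(c)\le CL$ for every base cell $c$ and every phase, where the sum is over the node lengths of that phase.
\end{lemma}

Since $m$ is odd, the numbers $o_i/R$ modulo one lie within $1/k$ of the $m$ distinct multiples of $1/m$. So, for each $R$, there are at most four offsets for which $c$ lies outside the plateau. Different phases use disjoint sets of lengths $R$. The average error on $c$ is therefore at most
\[
C\Bigl(\eta+\frac4m\Bigr)L+\frac{C\eta^{-3}(L+Z)}p\le C\eta L .
\]
With \eqref{eq:walls}, this proves the first bound in (i). The only terms of $W$ which are not affine on base cells are the terms $\ip\theta xY^\pm$. Thus \eqref{eq:shift} gives the second bound in (i), and the bound on $\|W\|_*$ in (ii).

For every $x$ and every $c\subseteq I$ we have $\|G_I\|_\infty\le C'\{1+\EE_{|I|}(c)\}$. This completes (ii), and shows that each $G_I(0)$ has second moment at most $C'$. Divergence-free fields have mean zero. So at an inner node, $G_I(0)$ has conditional mean zero given the variables of the ancestors. These at most $L$ terms are therefore orthogonal, and (iii) follows. \qed

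\section{Proofs of technical lemmas}\label{sec:technical}

\begin{proof}[Proof of Lemma \ref{lem:energy}]
For fixed $c$, the quantity $\{\sum_R\EE_R(c)\}^{1/2}$ is a seminorm of $x$. Its second moment is at most $CL$ by Doob's inequality. Bounding oscillations by integrals of $|\dot x|$, Hardy's inequality shows that it is at most $C\|x\|$. The claim follows from Gaussian concentration and a union bound over $c$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:majorant}]
The leaf contributes $L$, so consider the inner nodes. Fix $c$, a phase, and one offset for each length $R$. Let $\Pi_R$ be the orthogonal projection in $\HH$ which corresponds to $g_I$ for the chosen node of length $R$.

A unit vector in the range of $\Pi_{R'}$ has slope at most $(k/R')^{1/2}$, and vectors in the range of $\Pi_R$ are supported on an arc of length $R$. Hence $\|\Pi_R\Pi_{R'}\|\le(kR/R')^{1/2}$ for $R<R'$. Schur's test then gives $\|\sum_R\Pi_R\|\le C$.

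It follows that $\sum_R(Q_0^++Q_0^-)$ is a quadratic form in $x$ with operator norm at most $C$ and trace at most $L$. The same holds for the sum of $\|g\|^2$ over any set of at most $L/k$ of the lengths. Each such form is at most $CL$ outside an event of probability $n^{-\gamma-4}$. There are at most $(2m)^{L/\log k}\le n$ choices of offsets and sets, so it is likely that all these bounds hold for all $c$ and all phases. In that case at most $C/\eta$ lengths can have $\chi=1$, and their values $\|g\|^2$ sum to at most $CL$. Finally, the terms $\tau$ sum to at most $L$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:local}]
We have $\ell(1+v)\le v^2/2$ for $v\ge0$, and the reverse inequality on $[-1,0]$. Hence $\upsilon\ge0$. The function $2(\sqrt q-1)^2-\ell(q)$ is non-increasing and vanishes at $q=1$. So $1+\varphi(s)\le(1+s/2)^2$ for $s\ge-\sqrt2$, and this is trivial for smaller $s$. Thus $\upsilon(s)\le s^2/4$. Near zero, $\upsilon$ is analytic with $\upsilon(s)=s^2/6+O(|s|^3)$. Since $\varphi'=s/\log(1+\varphi)$ for $s>-\sqrt2$, we also have $|\upsilon'(s)|\le C|s|$. The bounds on $\Lambda$ and its gradient follow.

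For the last claim, identify the two ends of the cell. It suffices to bound the increment of $\Lambda$ along an arc $A$, of length $v$ say. Write $\dot f_c=a+b$, where $b:=\dot f_c\one_{\{|\dot f_c|>\eta\sqrt M\}}$. Then $\int|b|\le\|f_c\|^2/(\eta\sqrt M)\le C\eta\sqrt L$, so $b$ contributes at most $\frac14\int b^2+C\eta L$ to the increment. For the part $a$, at a cost of $C\eta L$ we may replace $M\upsilon(a/\sqrt M)$ by $a^2/6$ and then subtract the mean from $a$.

Write $\int_Aa=\sqrt{v(1-v)}\,y$ and $\int a^2=y^2+e$, where $e\ge0$. Then $\int_Aa^2\le(1-v)y^2+e$, and so
\[
\frac16\Bigl(\int_Aa^2-v\int a^2\Bigr)+\frac{z_c}2\int_Aa\le\Bigl\{\frac{1-2v}6+\frac{3v(1-v)}4\Bigr\}y^2+\frac e6+\frac{z_c^2}{12}.
\]
The expression in braces is at most $3/16+1/27<1/4$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:initial}]
In the usual dyadic construction, rounding errors accumulate to order $L$. To avoid this we split masses continuously and round only once.

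\medskip\noindent\emph{A continuous construction.}
For real $a>0$ and $v$, let
\[
b_a(v):=\frac{2^{-a}\Gamma(a+1)}{\Gamma(v+1)\Gamma(a-v+1)},
\]
where $\Gamma$ now denotes the Gamma function. Draw $v$ from the density proportional to $b_a$ on $[0,a]$. Let $\zeta_a$ be the increasing map which sends the standard normal law to the law of $y:=(2v-a)/\sqrt a$.

The density of $y$ has the form $e^{-U}$ with $U$ even. The trigamma function at $v+1$ lies between $1/(v+1)$ and $1/v$. Therefore
\[
(1+2/a)^{-1}\le U''(y)\le(1-y^2/a)^{-1}.
\]
Let $a\ge M/2$ and $y_0:=C_2\sqrt L$. By monotonicity of likelihood ratios, $|y|$ is stochastically smaller than the modulus of a centred normal variable of variance $1+2/a$. It is stochastically larger than the modulus of one of variance $1-y_0^2/a$, conditioned to be at most $y_0$. For $C_2$ large in terms of $C_1$, this conditioning moves the quantiles below by less than $1/n$. Hence
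\begin{equation}\label{eq:quantile}
|\zeta_a(z)-z|\le CL^{3/2}/a\qquad\text{for }|z|\le C_1\sqrt L .
\end{equation}

Give $[0,n]$ mass $n$. If a dyadic interval $I$ with $|I|\ge2M$ has mass $a$, give its left half the mass $a/2+\sqrt a\,\zeta_a(z_I')/2$, where $z'_I:=2g_I(1/2)$. Let $\tilde N$ be the resulting cumulative mass, and put $E(t):=\tilde N(t)-t-x(t)$ at the endpoints of base cells. On the likely event $\{Z\le CL\}$, all $|z_I|$ and $|z_I'|$ are at most $C_1\sqrt L$.

Suppose that $|\Delta_IE|\le C_1^2L$. Then $\sqrt a=|I|^{1/2}+z_I/2+O(L|I|^{-1/2})$. By \eqref{eq:quantile}, the value of $E$ at the midpoint of $I$ exceeds the average of its values at the ends by
\[
\tfrac14z_Iz_I'+O\bigl(L^{3/2}|I|^{-1/2}\bigr).
\]
For small $\eta$ this has modulus at most $C_1^2L/2$, so the assumption passes to both halves of $I$. Summing over scales gives $|E-D|\le CL/\sqrt K$. Moreover each base cell $c$ has mass $M+\sqrt Mz_c+O(L)\in[2M/3,3M/2]$.

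\medskip\noindent\emph{Rounding.}
Cauchy's cosine integral states that
\[
b_a(v)=\frac1{2\pi}\int_{-\pi}^\pi\cos^a(u/2)\,e^{iu(a/2-v)}\,du .
\]
By Fourier inversion and Poisson summation, the integral of $b_a$ over $\R$ and its sum over any translate of $\Z$ both equal one. For $a\ge1$, the reflection formula gives $|b_a(-v)|=|b_a(a+v)|\le C2^{-a}(1+v)^{-2}$ for $v>0$. So the integral and the sum remain $1+O(2^{-a})$ when restricted to $[0,a]$.

Let $\tilde N_r:=\tilde N(rM)$. On the set where all base cells have mass at least $M/2$, the vector $(\tilde N_r)_{0<r<2^J}$ therefore has density $\{1+O(n2^{-M})\}\varpi$, where
\[
\varpi:=n!\,2^{-Jn}\prod_{r=1}^{2^J}\frac1{\Gamma(\tilde N_r-\tilde N_{r-1}+1)} .
\]
At integer points, $\varpi$ is exactly the probability mass function of $(N(rM))_r$.

We round the coordinates one at a time. As a function of $\tilde N_r$, the weight $\varpi$ is proportional to $b_a(\tilde N_r-\tilde N_{r-1})$, where $a=\tilde N_{r+1}-\tilde N_{r-1}\ge M-2$. Integer values of $\tilde N_r$ correspond to a translate of $\Z$ in $[0,a]$. Let $v_*$ be a point of this lattice nearest to $a/2$. Working inwards from both ends of $[0,a]$, assign to each lattice point $v\ne v_*$ the next interval over which $b_a$ has integral $b_a(v)$. Assign the remaining interval to $v_*$; over it, $b_a$ has integral $b_a(v_*)\{1+O(a2^{-a})\}$. Since $b_a$ is symmetric and unimodal on $[0,a]$, each interval lies within distance one of its lattice point.

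This map replaces Lebesgue measure by counting measure in one coordinate, and increases the bound on the density by a factor $1+O(M2^{-M})$. After all coordinates are rounded, the restricted law is at most $1+O(n^22^{-M})$ times the law of $(N(rM))_r$. We can therefore couple these counts with the values of $x$ on the base grid so that it is likely that $|N(rM)-\tilde N_r|\le1$ for all $r$.

\medskip\noindent\emph{Inside a base cell.}
Condition on the variables constructed so far, and consider a base cell containing $a\in[M/2,2M]$ points. Let $q$ be the step function on $[0,1]$ whose values are $\kappa/a$ times the counts in the fine cells, and let $s:=\dot f_c/\sqrt a$. Write $\mu$ and $\nu$ for their laws, and put
\[
\mathcal I(q):=\int\ell(q),\qquad\mathcal J(s):=\frac12\int s^2,\qquad d(q,s):=\int\Bigl|q-1-s-\upsilon(s)+\int\upsilon(s)\Bigr| .
\]
We regard these as functions on step functions with $q\ge0$, $\int q=1$ and $\int s=0$, and call $\mathcal I$ and $\mathcal J$ costs. Let $b:=C_3/K$ with $C_3$ large.

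We first show that every $q$ or $s$ of cost at most $b$ has a partner of no greater cost with $d(q,s)\le C_4K^{-3/2}$. Given $s$, put $\bar\upsilon:=\int\upsilon(s)\le b/2$ and $q:=\{1+\varphi(s)\}/(1+\bar\upsilon)$. Then
\[
\mathcal I(q)=\frac{\int\ell(1+\varphi(s))-\ell(1+\bar\upsilon)}{1+\bar\upsilon}\le\mathcal J(s),\qquad q-1-s=\frac{\upsilon(s)-\bar\upsilon-\bar\upsilon s}{1+\bar\upsilon},
\]
which gives the bound on $d$. Given $q$, let $s'\ge-\sqrt2$ solve $\varphi(s')=q-1$, and put $s:=s'-\int s'$. Then $\mathcal J(s)\le\mathcal I(q)$ and $q-1-s=\upsilon(s')-\int\upsilon(s')$. Since $|\int s'|=\int\upsilon(s')\le b/2$, the bound on $d$ follows from $|\upsilon'(v)|\le C|v|$.

Call $q$ and $s$ \emph{related} if $d(q,s)\le2C_4K^{-3/2}$. We claim that they can be coupled so as to be related with probability at least $1-n^{-\gamma-2}$. By the theorem of \citet{strassen}, it suffices to show that
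\[
\mu(A)+\nu(A')\le1+n^{-\gamma-2}
\]
whenever no element of $A$ is related to an element of $A'$. The dimension $\kappa$ is fixed. So, under either law and uniformly for $j\le b$, the set of points of cost at least $j$ has probability at most $e^{-aj+o(a)}$. Also, a ball of fixed radius about a point of cost at most $j$ has probability at least $e^{-aj-o(a)}$.

There is a fixed $r>0$ such that any two points of cost below $r$ are related. Hence one of the two sets has infimal cost $j\ge r$. Suppose that it is $A'$; the other case is symmetric. If $j\ge b$, then $\nu(A')\le n^{-\gamma-2}$ by the choice of $C_3$. Otherwise, for a small fixed $\varepsilon>0$, choose $s\in A'$ of cost at most $\min\{b,(1+\varepsilon)j\}$. Move its partner a fraction $\varepsilon$ of the way towards the point of zero cost. By convexity, the resulting point has cost at most $j-\varepsilon^2r$. By uniform continuity of $d$ on bounded sets, all points in a ball of fixed radius about it are related to $s$. Thus $1-\mu(A)\ge e^{-aj+a\varepsilon^2r-o(a)}\ge\nu(A')$, which proves the claim.

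Use this coupling independently in every base cell. It is likely that, at all endpoints of fine cells, the deviation of $N$ from its linear interpolation on the base cell is within $CL/\sqrt K$ of
\[
\sqrt a\,f_c(u)+a\int_0^1\bigl(\one_{\{v\le u\}}-u\bigr)\upsilon\bigl(\dot f_c(v)/\sqrt a\bigr)\,dv .
\]
We have $a=M+\sqrt Mz_c+O(L)$, and it is likely that $\|x\|_*^2\le CL$. By the bounds on $\upsilon$ and $\upsilon'$, the last display is then $\sqrt Mf_c(u)+\Lambda(u)+O(L/\sqrt K)$. Finally, for large $\kappa$, a Chernoff bound shows it to be likely that no fine cell contains more than $\eta L$ points. This extends the estimate to all $t$.
\end{proof}

\section{Proofs of the corollaries}\label{sec:cor}

\begin{proof}[Proof of Corollary \ref{cor:constants}]
If $A<1/4$, then taking $\xi$ to be a small multiple of $L$ in \eqref{eq:kmt} contradicts Theorem~\ref{thm:main}. For the exponent, let $r:=L^2$. Since $N(r)\ge0$,
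\[
\Prob\{\|\Rem\|_\infty\ge r\}\ge\Prob\{\beta(r)\le-2r\}=e^{-(2+o(1))r}.
\]
Comparing this with \eqref{eq:kmt} gives $\lambda\le2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:prokhorov}]
The upper bound is Theorem~\ref{thm:tail} with $\gamma=1/2$. For the lower bound, let $c<3/4$ and choose $\gamma\in(0,1/2)$ with $c<(1+\gamma)/2$. By Theorem~\ref{thm:tail}, for large $n$ every coupling satisfies $\Prob\{\osc\Rem>cL\}>n^{-\gamma}>cL/\sqrt n$. Hence $\pi_n\ge cL/\sqrt n$.
\end{proof}

\end{document}
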